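\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kh}{\mathfrak h}
\newcommand{\kn}{\mathfrak n}
\newcommand{\kp}{\mathfrak p}
\newcommand{\ks}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
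\newcommand{\cW}{\mathcal W}

\begin{document}

\title{The central limit theorem for densities on connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the density of a random walk at its own position, for any absolutely continuous driving measure on any connected Lie group. Its logarithm is an explicit last passage functional of a Euclidean projection of the trajectory, with an error $O(\log n)$ under an exponential moment. Under a second moment we deduce a central limit theorem and an invariance principle for the logarithm of the density. We characterize when the limit is Gaussian, find the second term in the expansion of the entropy, and give a Berry-Esseen bound on solvable groups. The method also shows that the volume of balls in a connected Lie group is an explicit exponential, up to a polynomial factor. The main tool is a Carath\'eodory-type lemma for complex polynomial maps.
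\end{abstract}

\tableofcontents

\section{Introduction}

Let $S_n=X_1\cdots X_n$ be a product of independent random variables with law $\mu$ in a Lie group $G$. A basic question about the distribution $\mu^{*n}$ of $S_n$ is how much room it occupies in $G$. When $\mu^{*n}$ has a density $\varphi_n$ with respect to the left Haar measure, this is measured by $1/\varphi_n(S_n)$, or equivalently by
$$\cI_n=-\log\varphi_n(S_n).$$

On $\R^d$, a walk with finite variance occupies a volume of order $n^{d/2}$. On a simply connected nilpotent group, B\'enard and Breuillard \cite{BB1,BB2} found the dilations under which $\mu^{*n}$, once recentered, has a smooth limit. Their determinant is again a power of $n$, but the exponent depends on the drift. For the heat kernel of a symmetric space of non-compact type, the estimates of Anker and Ji \cite{AJ} show that $\cI_n$ grows linearly, with Gaussian fluctuations of size $\sqrt n$.

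As is pointed out in \cite{BB1}, a general Lie group offers no canonical renormalization, so that even the statement of a central limit theorem is problematic. The variable $\cI_n$ needs neither dilations nor a linear representation. We shall prove that it satisfies a central limit theorem on \emph{every} connected Lie group. The following example shows what kind of answer to expect.

\begin{example}[The group Sol]
Let $G=\R\ltimes\R^2$, where $z\in\R$ acts by $\mathrm{diag}(e^z,e^{-z})$, and let $\mu$ have a compactly supported density. Denote by $z_n$ the projection of $S_n$ to $\R$. In this case our main theorem says that almost surely
$$\cI_n=\max_{j\le n}z_j-\min_{j\le n}z_j+O(\log n).$$
If $\E z_1\neq0$, the fluctuations of $\cI_n$ are Gaussian. If $\E z_1=0$, then $\cI_n/\sqrt n$ converges in law to the range of a Brownian motion. Thus the answer involves the whole trajectory of the projected walk, and the nature of the limit depends on the drift.
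\end{example}

As far as we know, only the first order behavior of $\cI_n$ has been studied on general Lie groups. Derriennic \cite{De} identified $\lim\E\cI_n/n$ with the entropy of the Poisson boundary. For bounded densities with finite entropies, Forghani and Tiozzo \cite{FT} proved that $\liminf\cI_n/n$ almost surely takes the same value. Varopoulos' theory \cite{Va} applies to all connected Lie groups, but it describes the decay of $\varphi_n$ near the identity. On a group of exponential growth this region carries very little of the mass. Precise estimates in the bulk are available for centered walks on groups of polynomial growth \cite{Al}.

Central limit theorems for other quantities are known under algebraic assumptions. For norms of matrix products we refer to Benoist and Quint \cite{BQ}, whose theorem we shall use, and to Barrientos and Malicet \cite{BM}. Maxima of Brownian motions appear in the work of Grincevi\v{c}ius \cite{Gr} on the affine group, and in that of Brofferio, Salvatori and Woess \cite{BSW} on Sol. Last passage functionals arise from Brownian motion on symmetric spaces in \cite{BJ,BBO}.

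Like Varopoulos, we separate an abelian projection of the walk from the rest, which is a product of $n$ dilated elements of a nilpotent group. As in Malliavin calculus, the Jacobian of this product bounds the occupied volume from below. The difficulty is the opposite bound. It requires a Sard theorem that is uniform in the number of factors, and also in the exponentially many trajectories of the projection. We obtain it by showing that, \emph{over the complex numbers, all but a bounded number of the factors can be erased}, at the cost of enlarging the others polynomially.

\subsection{Main results}

Let $G$ be a non-compact connected Lie group with a left-invariant Riemannian metric. We write $|g|$ for the distance from $g$ to the identity and $m$ for the left Haar measure. Throughout, $\mu=\varphi m$ is an absolutely continuous probability measure, and its moments are those of $|X_1|$.

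The results involve two objects attached to $G$, whose construction is given in Section \ref{setup}. The group $G$ has a closed cocompact solvable subgroup $P$, which is $G$ itself if $G$ is solvable. The quotient of the nilradical of $P$ by its maximal torus is a simply connected nilpotent group $(\kn,*)$, say of dimension $d$. The first object is the morphism
$$\sigma=(\sigma^1,\dots,\sigma^d):P\to\R^d$$
listing the logarithms of the moduli of the eigenvalues of $\Ad(p)^{-1}$ on $\kn$. Its image is a vector subspace $\ka$. We extend $\sigma$ to $G$ using cocompactness and set $\sigma_j=\sigma(S_j)$. This is an ordinary random walk if $G$ is solvable, and a linear image of the Iwasawa cocycle if $G$ is semisimple.

The second object is a finite set $\cW$ of words $(\chi_0,\dots,\chi_k)$, read off from the Jacobian of the $k$-fold product in $(\kn,*)$. Their letters are the linear forms $a\mapsto a^J:=\sum_{i\in J}a^i$ on $\ka$, where $J\subseteq\{1,\dots,d\}$. For a continuous path $\gamma$ in $\ka$, define the \emph{last passage functional}
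\begin{equation}\label{defL}
\cL_t(\gamma)=\max_{(\chi_l)\in\cW}\ \max_{0=t_0\le t_1\le\dots\le t_{k+1}=t}\ \sum_{l=0}^k\chi_l\big(\gamma(t_{l+1})-\gamma(t_l)\big).
\end{equation}
For a sequence we use the same formula with integer times. We set $L_n=\cL_n(\sigma_0,\dots,\sigma_n)$.

Errors will be measured by
$$\rho_n=\max_{0\le i\le n-\lceil\log n\rceil}\ \sum_{j=i+1}^{i+\lceil\log n\rceil}(1+|X_j|).$$

\begin{theorem}[Density formula]\label{main}
Let $\mu$ be any absolutely continuous probability measure on $G$. For every $q>0$ there is $A>0$ such that for all large $n$,
$$\PP\big(|\cI_n-L_n|>A\rho_n\big)\le n^{-q}.$$
In particular, if $\mu$ has a finite exponential moment, then almost surely
$$\varphi_n(S_n)=n^{O(1)}e^{-L_n}.$$
\end{theorem}

Assume now that $\mu$ has a finite second moment. We shall see that $(\sigma_{\lfloor nt\rfloor}-nt\lambda)/\sqrt n$ converges to a centered non-degenerate Brownian motion $W$ on $\ka$, for some \emph{drift} $\lambda\in\ka$. Set
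$$h=\sum_{i=1}^d\max(\lambda^i,0)=\max_J\lambda^J.$$
A letter $\chi$ is called \emph{dominant} if $\chi(\lambda)=h$. Erase the other letters from each word of $\cW$, discard the words that become empty, and let $\cL^\lambda_t$ be the functional defined as in \eqref{defL} by the resulting words.

\begin{theorem}[Central limit theorem]\label{clt}
If $\mu$ has a finite second moment, then we have the convergence in law
$$\frac{-\log\varphi_n(S_n)-nh}{\sqrt n}\ \longrightarrow\ Z:=\cL_1^\lambda(W).$$
Moreover, with $\cI_0=0$, the process $\big((\cI_{\lfloor nt\rfloor}-nth)/\sqrt n\big)_{t\in[0,1]}$ converges in law to $(\cL^\lambda_t(W))_{t\in[0,1]}$ for the uniform topology.
\end{theorem}

The law of $Z$ depends on $\mu$ only through $\lambda$ and the covariance of $W$. Whether it is Gaussian depends on $\lambda$ alone.

\begin{theorem}[Characterization of the Gaussian case]\label{gauss}
Keep the assumptions of Theorem \ref{clt}. The following are equivalent.
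\begin{itemize}
\item[i)] For every $i$ such that $\lambda^i=0$, the morphism $\sigma^i$ is trivial.
\item[ii)] The variable $Z$ is Gaussian, possibly constant.
\item[iii)] $\E Z=0$.
\end{itemize}
If they hold, $Z$ is non-constant exactly when $h>0$. If they fail, then $\E Z>0$.
\end{theorem}

\begin{corollary}[Second order expansion of the entropy]\label{entropy}
If $\mu$ has a bounded density and a finite second moment, then
$$\Ent(\mu^{*n}):=-\int_G\varphi_n\log\varphi_n\,dm=nh+\sqrt n\,\E Z+o(\sqrt n).$$
\end{corollary}

On solvable groups we also obtain the rate of convergence.

\begin{theorem}[Berry-Esseen estimate]\label{BE}
Assume that $G$ is solvable and $\mu$ has a finite exponential moment. For every $q>0$ there is $A>0$ such that, for all large $n$, the variables $S_n$ and $Z$ can be coupled with
$$\PP\left(\Big|\frac{\cI_n-nh}{\sqrt n}-Z\Big|>A\frac{\log n}{\sqrt n}\right)\le n^{-q}.$$
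If $\varphi$ is bounded, the error term in Corollary \ref{entropy} is $O(\log n)$.
\end{theorem}

The covering estimate behind Theorem \ref{main} is deterministic, and it has a purely geometric consequence. Let $B(R)$ be the ball of radius $R$ about the identity, and set
$$\delta=\sup_{p\in P\smallsetminus\{1\}}\ \frac1{|p|}\sum_{i=1}^d\max(\sigma^i(p),0).$$

\begin{theorem}[Volume of balls]\label{balls}
There is $A>0$ such that for all large $R$,
$$A^{-1}e^{\delta R}\le m(B(R))\le R^Ae^{\delta R}.$$
\end{theorem}

For solvable $G$, the exponent $\delta$ is simply the largest norm of the differential of a morphism $\sigma^J$. Estimates of this type were known for particular spaces, such as symmetric spaces \cite{Kn} and Sol \cite{Sc}. Note that $G$ has exponential growth exactly when $\sigma\ne0$. Hence, on a solvable group of exponential growth, every walk as in Corollary \ref{entropy} with $\E\sigma(X_1)=0$ satisfies $\Ent(\mu^{*n})\sim c\sqrt n$ with $c>0$.

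\medskip
\noindent\emph{Remark}. Brownian motion on a connected homogeneous Riemannian manifold, observed at integer times, is the projection of a random walk on the identity component of the isometry group. This walk has a bounded density and exponential moments. Theorems \ref{main}--\ref{gauss} and Corollary \ref{entropy} therefore describe the heat kernel along Brownian paths on any such manifold.

\medskip
\noindent\emph{Remark}. The case $G=\R^d$ shows that the logarithmic errors in Theorems \ref{main} and \ref{BE} cannot be removed. We do not determine the polynomial factor. On groups of polynomial growth $L_n=0$, so that this factor is all there is; for nilpotent groups it is the subject of \cite{BB1,BB2}. Unlike those papers, we need $\mu$ to have a density.

\subsection{Organization of the paper}

Section \ref{setup} defines $\sigma$ and $\cW$. Section \ref{poly} studies long products of dilated elements in a nilpotent group. In Section \ref{two} we bound from both sides the volume occupied by the walk, and prove Theorems \ref{main} and \ref{balls}. The limit theorems are deduced in Section \ref{limit}.

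\section{Set-up and notation}\label{setup}

\subsection{The cocompact solvable subgroup}

Fix a Levi decomposition $\kg=\ks\ltimes\mathfrak r$ of the Lie algebra of $G$ and an Iwasawa decomposition $\ks=\mathfrak k\oplus\ka_\ks\oplus\kn_\ks$. Let $P^\circ$ be the connected subgroup with Lie algebra $\kp=\ka_\ks\oplus\kn_\ks\oplus\mathfrak r$. We set $P=Z_GP^\circ$, where $Z_G$ is the center of $G$.

The group $P$ is closed and cocompact. To see this, let $P'$ be the preimage in $G$ of the subgroup $\exp(\ka_\ks)\exp(\kn_\ks)$ of the adjoint group of $\kg/\mathfrak r$. It is closed and cocompact. Its identity component is $P^\circ$, and $P'=Z_SP^\circ$, where $Z_S$ is the center of the connected subgroup $S$ with Lie algebra $\ks$. The linear semisimple group $\Ad(S)$ has finite center, so $Z_S\cap Z_G$ has finite index in $Z_S$. Thus $P$ is an open subgroup of finite index in $P'$.

Choosing a Borel section of $G\to P\backslash G$ with values in a compact set $K$, we write
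$$g=p(g)\kappa(g),\qquad p(g)\in P,\quad\kappa(g)\in K,$$
where $\kappa(g)$ depends only on $Pg$ and $\kappa(1)=1$.

Let $N$ be the nilradical of $P^\circ$. It is closed, connected and normal in $P$, and $P/N$ is abelian. Its maximal compact subgroup $T$ is a torus, central in $P$. We identify the simply connected group $N/T$ with its Lie algebra $\kn$, endowed with the Campbell-Hausdorff product $*$, and denote by $\bar u\in\kn$ the image of $u\in N$. Let $d$ and $s$ be the dimension and the step of $\kn$. Since $G$ is not compact, $d\ge1$. We set
$$k=sd+1.$$

\subsection{Weights and dilations}

Let $\kh$ be a Cartan subalgebra of $\kp$, and let $H$ be the closed subgroup generated by $Z_G$ and $\exp\kh$. It is nilpotent, and $P=NH$ because $\kp=[\kp,\kp]+\kh$.

Decompose $\kn\otimes\C$ into generalized weight spaces for $\kh$, and group together the weights having the same real part. This yields an $H$-invariant grading of the Lie algebra $\kn$. Choose a basis $e_1,\dots,e_d$ of homogeneous vectors. By Lie's theorem there are morphisms $\sigma^i:P\to\R$, trivial on $N$ and $Z_G$, such that for $c\in H$ all eigenvalues of $\Ad(c)^{-1}$ on the homogeneous component containing $e_i$ have modulus $e^{\sigma^i(c)}$. We set $\ka=\sigma(P)$ and $\sigma(g)=\sigma(p(g))$. For $p\in P$ and $g,x\in G$,
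\begin{equation}\label{lip}
\sigma(pg)=\sigma(p)+\sigma(g),\qquad\|\sigma(gx)-\sigma(g)\|\ll1+|x|.
\end{equation}
For $a\in\ka$, the \emph{dilation} $D(a):e_i\mapsto e^{a^i}e_i$ is an automorphism of $\kn$ commuting with $\Ad(H)$.

\subsection{Norms and asymptotic notations}

We use the sup norm in the basis $(e_i)$ and the volume form $\vol=dy^1\wedge\dots\wedge dy^d$. This form is invariant under left and right translations of $(\kn,*)$. We denote by $U\subseteq N$ the preimage of the unit cube of $\kn$. It is compact and symmetric.

A polynomial differential form is a linear combination of \emph{monomials}, that is, of products of coordinates and of differentials of coordinates. The \emph{degree} of a monomial is its number of factors, differentials included. The norm $\|\omega\|$ of a form is the largest modulus of its coefficients.

The constants in $\ll$ and $O(\cdot)$ depend on $G$, on the choices above and, where relevant, on $\mu$. The integer $n$ is always assumed large, and $r$ denotes a real number with $r\ge\log n$. Thus constants and fixed powers of $nr$ are all $e^{O(r)}$.

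\subsection{The words}

Let $\omega_j$ be the pull-back of $\vol$ by the product map $\kn^j\to\kn$, $(y_1,\dots,y_j)\mapsto y_1*\dots*y_j$. Its monomials have degree at most $sd<k$. Let $M$ be a monomial occurring in $\omega_k$ and let $0\le l\le k$. Applying $D(a)$ to each of $y_1,\dots,y_l$ multiplies $M$ by $e^{\chi^M_l(a)}$, for a linear form $\chi_l^M$ on $\ka$. We define
$$\cW=\{(\chi_0^M,\dots,\chi_k^M)\ :\ M\text{ occurs in }\omega_k\}.$$
Since $\chi^M_0=0$, the functional $\cL_t$ is non-negative. It is Lipschitz for the uniform norm, uniformly in $t$.

\begin{lemma}\label{letters}
The letters occurring in the words of $\cW$ are exactly the forms $a\mapsto a^J$ with $J\subseteq\{1,\dots,d\}$.
\end{lemma}

\begin{proof}
Clearly $\chi^M_0=0$ and $\chi^M_k(a)=\sum_ia^i$. Let $0<l<k$, $y=y_1*\dots*y_l$ and $y'=y_{l+1}*\dots*y_k$. Denote by $\vartheta_L,\vartheta_R$ the left and right Maurer-Cartan forms. We have $\vartheta_L(y*y')=\Ad(y')^{-1}(\vartheta_L(y)+\vartheta_R(y'))$ and $\det\Ad(y')=1$. Hence
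$$\omega_k=\sum_J\pm\bigwedge_{i\in J}\vartheta_L^i(y)\wedge\bigwedge_{i\notin J}\vartheta^i_R(y').$$
Applying the automorphism $D(a)$ to $y_1,\dots,y_l$ multiplies the term of index $J$ by $e^{a^J}$. So every letter has the stated form. Conversely, evaluation at the origin shows that $\bigwedge_{i\in J}dy_1^i\wedge\bigwedge_{i\notin J}dy_2^i$ occurs in $\omega_k$.
\end{proof}

\begin{example}
Write $b_t=\gamma(1)-\gamma(t)$. If $\kn$ is abelian, then $\cL_1(\gamma)=\sum_i\max_tb^i_t$. If $\kn$ is the Heisenberg algebra with $[e_1,e_2]=e_3$, the order of the times matters, and computing the $3\times3$ minors gives
$$\cL_1(\gamma)=\max_{t\le t'}(b^1_t+b^2_{t'})+\max_{t\le t'}(b^2_t+b^1_{t'}).$$
Such expressions are familiar from the path model for $\mathrm{SL}_3$ \cite{BBO}. One may think of $\cL$ as an analogue, for an arbitrary Lie group, of the dimension of the Mirkovi\'c-Vilonen cycle attached to a path \cite{GL}.
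\end{example}

\subsection{Decomposition of a trajectory}

Given $b_0,\dots,b_n\in\ka$, we define the \emph{dilated product}
$$F_b:\kn^{n+1}\to\kn,\qquad F_b(y)=D(b_0)y_0*\dots*D(b_n)y_n.$$

\begin{lemma}\label{decomp}
There is a compact symmetric neighborhood $\Omega$ of $1$ in $H$ with the following property. Let $w\le n$ and let $p_0,\dots,p_w\in P$ satisfy $|p_j^{-1}p_{j+1}|\ll r$. Set $b_j=\sigma(p_w)-\sigma(p_j)$. Then
$$p_w=p_0\,c\,u\qquad\text{with}\quad c\in\Omega^{O(nr)},\quad u\in N,\quad\bar u=F_b(y),$$
where $\|y_j\|\le e^{O(r)}$ and $y_w=0$.

Moreover, there are automorphisms $Q_j$ of $\kn$, with $\|Q_j^{\pm1}\|\le e^{O(r)}$, such that for all $v_0,\dots,v_w\in N$ we have
$$(p_0v_0p_0^{-1})\cdots(p_wv_wp_w^{-1})\,p_w=p_0\,c\,u',\qquad\bar u'=F_b\big((Q_j\bar v_j*y_j)_{j}\big).$$
\end{lemma}

\begin{proof}
By the Milnor-\v{S}varc lemma, $P$ has a compact generating set for which the word length of $p$ is $O(1+|p|)$. The surjection $H\to P/N$ is open, so this set lies in $\Omega'\Omega$ for compact sets $\Omega'\subseteq N$ and $\Omega\subseteq H$, with $\Omega$ as in the statement. Write $p_j^{-1}p_{j+1}$ as a product of $O(r)$ generators and move the factors from $\Omega$ to the right. We get $p_j^{-1}p_{j+1}=u_jc_j$ with $c_j\in\Omega^{O(r)}$ and $\|\bar u_j\|\le e^{O(r)}$.

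Set $u_w=1$, $\tilde c_j=c_j\cdots c_{w-1}$ and $c=\tilde c_0$. The left-hand side of the last formula of the statement is
$$p_0(v_0u_0c_0)\cdots(v_{w-1}u_{w-1}c_{w-1})v_w=p_0\,c\prod_{j=0}^w\tilde c_j^{\,-1}v_ju_j\tilde c_j.$$
For $c'\in H$ put $Q(c')=D(\sigma(c'))^{-1}\Ad(c')^{-1}$. The map $Q$ is an anti-morphism. Its values are simultaneously triangular over $\C$, with diagonal entries of modulus one. So $\|Q(c')^{\pm1}\|\le(nr)^{O(1)}$ on $\Omega^{O(nr)}$. Since $\sigma(\tilde c_j)=b_j$, we may take $Q_j=Q(\tilde c_j)$ and $y_j=Q_j\bar u_j$.
\end{proof}

\section{Dilated products on a nilpotent Lie group}\label{poly}

In this section we show that the single number $\|F_b^*\vol\|$ governs the size of the image of $F_b$. We first compute this number. We then treat polynomial maps in a bounded number of variables, and finally reduce long products to that case.

\subsection{The Jacobian}

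\begin{lemma}\label{jac}
Let $w\ge k$, let $a_0,\dots,a_w\in\ka$ and $b_j=a_w-a_j$. Then
$$\cL_w(a)-O\big(1+\max_j\|a_{j+1}-a_j\|\big)\le\log\|F_b^*\vol\|\le\cL_w(a)+O(1).$$
\end{lemma}

\begin{proof}
A monomial of $\omega_{w+1}$ involves fewer than $k$ of the variables $y_0,\dots,y_w$. Fix $t_1<\dots<t_k$ and set the other variables to zero. We see that the monomials of $\omega_{w+1}$ involving only $y_{t_1},\dots,y_{t_k}$ are those of $\omega_k$, with the same coefficients. In $F_b^*\vol$, the coefficient of such a monomial $M$ is multiplied by the exponential of
$$\sum_{l=1}^k(\chi^M_l-\chi^M_{l-1})(a_w-a_{t_l})=\sum_{l=0}^k\chi_l^M(a_{t_{l+1}}-a_{t_l}),$$
where $t_0=0$ and $t_{k+1}=w$. Thus, up to $O(1)$, $\log\|F_b^*\vol\|$ is the maximum in \eqref{defL} restricted to $t_1<\dots<t_k$. A weakly increasing $k$-tuple can be made strictly increasing by moving each entry by at most $k$.
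\end{proof}

\subsection{Polynomial maps in few variables}

We use two standard results.

\begin{fact}[Sublevel sets \cite{CW}]\label{remez}
Let $\Delta\neq0$ be a real polynomial of degree at most $e\ge1$ in $\ell$ variables. For $\varepsilon>0$,
$$\Leb\{v\in[-1,1]^\ell:|\Delta(v)|\le\varepsilon\|\Delta\|\}\ll_{e,\ell}\varepsilon^{1/e}.$$
\end{fact}

\begin{fact}[Semialgebraic families {\cite[Chapter 6]{vdD}, \cite[Chapter 5]{YC}}]\label{semialg}
Every semialgebraic surjection has a semialgebraic section. If $\Sigma$ ranges over a semialgebraic family of sets of dimension at most $d$, then the $d$-dimensional Hausdorff measure of the intersection of $\Sigma$ with a ball of radius $R$ is $O(R^d)$, uniformly in the family.
\end{fact}

In the next two lemmas, $f$ is a polynomial map of degree at most $s$ in $\ell\le kd$ variables. We set $\theta=1/(2sd)$.

\begin{lemma}\label{spread}
Let $f:\R^\ell\to\R^d$ satisfy $\|f^*\vol\|\ge V>0$. For every Borel function $\psi:\R^d\to[0,1]$,
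$$\int_{[-1,1]^\ell}\psi(f(v))\,dv\ll\big(\|\psi\|_{L^1}/V\big)^\theta.$$
\end{lemma}

\begin{proof}
Some $d\times d$ minor $\Delta$ of the differential of $f$ has $\|\Delta\|\ge V$. By Fact \ref{remez}, the set $\{|\Delta|\le\varepsilon V\}$ contributes $O(\varepsilon^{2\theta})$. On its complement, fix the $\ell-d$ variables that do not index a column of this minor, and change variables in the other $d$. By B\'ezout's theorem each point has at most $s^d$ regular preimages. This part thus contributes $O(\|\psi\|_{L^1}/(\varepsilon V))$. Take $\varepsilon^2=\|\psi\|_{L^1}/V$, or let $\varepsilon\to0$ if this ratio vanishes.
\end{proof}

The opposite bound is a variant of Yomdin's quantitative Sard theorem \cite{YC}. It is important for us that complex preimages are allowed.

\begin{lemma}\label{sard}
Let $f:\C^\ell\to\C^d$ and $R\ge1$. The compact set $Y=\R^d\cap f(\{\|z\|\le R\})$ satisfies
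$$\Leb(Y)\ll R^{sd}\,\|f^*\vol\|,$$
where $\vol$ is extended to $\C^d$ as a holomorphic form.
\end{lemma}

\begin{proof}
Apply Fact \ref{semialg} with $R$ and the coefficients of $f$ as parameters. It provides a semialgebraic set $\Sigma\subseteq\{\|z\|\le R\}$ that $f$ maps bijectively onto $Y$, and whose $d$-dimensional measure is $O(R^d)$. Split $\Sigma$ into finitely many real submanifolds. Those of dimension less than $d$ have negligible image. On the others, $f$ takes real values, and the pull-back of the Lebesgue form of $\R^d$ is the restriction of the holomorphic form $f^*\vol$. On unit tangent vectors this form is $O(R^{(s-1)d}\|f^*\vol\|)$. The area formula concludes.
\end{proof}

\subsection{Reducing the number of variables}

For linear maps, the following statement is a form of Carath\'eodory's theorem. The proof rests on the classical observation that a complex variety of low degree in a space of large dimension contains a line through each of its points.

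\begin{lemma}[Erasing variables]\label{cara}
Let $f:\C^\ell\to\C^d$ be a polynomial map of degree at most $s$, with $\ell$ arbitrary. For every $y\in\C^\ell$ there is $z\in\C^\ell$, with fewer than $k$ non-zero coordinates, such that
$$f(z)=f(y)\qquad\text{and}\qquad\|z\|\le2\ell^{2k}\|y\|.$$
\end{lemma}

\begin{proof}
Assume that $y$ has $w\ge k$ non-zero coordinates. Split them into $k$ groups, each of size at least $w/(2k)$, and write $y=y^{(1)}+\dots+y^{(k)}$ accordingly. Consider the map
$$\C^k\to\C^d,\qquad\zeta\mapsto f\Big(y+\sum_i\zeta_iy^{(i)}\Big)-f(y).$$
The homogeneous components of its coordinates are $sd$ forms of positive degree in $k>sd$ variables. They have a common zero $\zeta\neq0$. After rescaling, all $|\zeta_i|$ are at most $1$ and some $\zeta_i$ equals $-1$. The point $y'=\sum_i(1+\zeta_i)y^{(i)}$ satisfies $f(y')=f(y)$ and $\|y'\|\le2\|y\|$. It has at most $(1-\frac1{2k})w$ non-zero coordinates. The process stops after at most $1+2k\log\ell$ steps.
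\end{proof}

\noindent\emph{Remark}. The lemma fails over $\R$: the real fiber of $y\mapsto(\sum y_i,\sum y_i^2)$ through $(1,\dots,1)$ is a single point.

\begin{proposition}[Uniform Sard theorem]\label{usard}
Let $R\ge1$ and $V>0$. Consider all the points $F_b(y)$, where $b\in\ka^{n+1}$ and $y\in\kn^{n+1}$ satisfy
$$\|b_j\|\le R,\qquad\|y_j\|\le R,\qquad\|F_b^*\vol\|\le V.$$
They lie in a compact subset of $\kn$ of measure at most $(nR)^{O(1)}V$.
\end{proposition}

Note that $b$ is allowed to vary as well as $y$.

\begin{proof}
Apply Lemma \ref{cara} to the complexification of $F_b$. We get indices $t_1<\dots<t_k$ and vectors $z_l\in\kn\otimes\C$, of norm $O(n^{2k}R)$, such that
$$F_b(y)=f(z):=D(b_{t_1})z_1*\dots*D(b_{t_k})z_k.$$
The coefficients of $f^*\vol$ are among those of $F_b^*\vol$, so $\|f^*\vol\|\le V$. Replace each $b_{t_l}$ by a nearest point in a fixed lattice of $\ka$, and absorb the difference in $z_l$. This changes $\|z\|$ and $\|f^*\vol\|$ by bounded factors. There are now only $O(R^{kd})$ possible maps $f$. As $F_b(y)$ is real, it remains to apply Lemma \ref{sard} to each of those that occur.
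\end{proof}

To bound the occupied volume from below, we shall freeze variables rather than erase them.

\begin{lemma}[Freezing variables]\label{freeze}
Let $\omega\neq0$ be a polynomial form on $\kn^{w+1}$ whose monomials have degree at most $k$. Let $y\in\kn^{w+1}$, and let $\|y\|_1$ be the sum of the moduli of its coordinates. There is a set $I$ of at most $k$ indices such that the form on $\kn^I$ obtained by freezing the $j$-th variable at $y_j$, for all $j\notin I$, has norm at least $\frac12(1+3\|y\|_1)^{-k}\|\omega\|$.
\end{lemma}

\begin{proof}
Write $\omega=\sum c_MM$ and $R=1+3\|y\|_1$. Choose $M$ maximizing $|c_M|R^{\deg M}$, so that $|c_M|\ge R^{-k}\|\omega\|$. Let $I$ be the set of indices appearing in $M$. After freezing, the coefficient of $M$ is $\sum_{M'}c_{M'M}M'(y)$, where $M'$ ranges over the products of frozen coordinates. By maximality, $|c_{M'M}|\le|c_M|R^{-\deg M'}$. The terms with $M'\ne1$ therefore add up in modulus to at most $|c_M|\sum_{e\ge1}(\|y\|_1/R)^e\le|c_M|/2$.
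\end{proof}

\section{The two volume estimates}\label{two}

We now return to $G$. In this section $S_j,\sigma_j,L_n,\rho_n$ are viewed as functions of a sequence of increments $x=(x_1,\dots,x_n)\in G^n$. We write $p_j=p(S_j)$ and $\kappa_j=\kappa(S_j)$, so that $p_i^{-1}p_j=\kappa_i\,x_{i+1}\cdots x_j\,\kappa_j^{-1}$.

\subsection{Covering}

\begin{proposition}[Covering]\label{cover}
Let $V\ge1$. The products $S_n$ of all the sequences $x\in G^n$ with $\max_j|x_j|\le r$ and $L_n\le\log V$ lie in a Borel set of measure at most $e^{O(r)}V$.
\end{proposition}

\begin{proof}
Lemma \ref{decomp} gives $S_n=cu\kappa_n$ with $c\in\Omega^{O(nr)}$ and $\bar u=F_b(y)$. Here $\|b_j\|\ll nr$, and $\|F_b^*\vol\|\ll V$ by Lemma \ref{jac}.

Compactly generated nilpotent groups have polynomial growth \cite{Gu}. So $\Omega^{O(nr)}$ is covered by $e^{O(r)}$ sets $c'\Omega^2$. Write $c=c'c''$ with $c''\in\Omega^2$, and put $u'=c''u\,c''^{-1}$. Then $S_n\in c'u'\Omega^2K$.

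Let $Y\subseteq N$ be the set of all the elements $u'$ obtained in this way. Recall that $\Ad(c'')$ commutes with dilations, and that $b_n=0$ and $y_n=0$. Hence for $v\in U$, the image of $u'v$ in $\kn$ is
$$F_b\big(\Ad(c'')y_0,\dots,\Ad(c'')y_{n-1},\bar v\big).$$
By Proposition \ref{usard}, $YU$ lies in a subset of $N$ of Haar measure at most $e^{O(r)}V$. Considering a maximal disjoint family of sets $u''U$ with $u''\in Y$, we cover $Y$ by at most $e^{O(r)}V$ sets $u''U^2$. All the products $S_n$ thus lie in the union of $e^{O(r)}V$ left translates of the compact set $U^2\Omega^2K$.
\end{proof}

\subsection{Non-concentration}

Fix a bounded Borel set $\Xi\subseteq G$ on which $\varphi$ is bounded. Constants may now depend on $\Xi$. A time $t\in\{0,\dots,n-1\}$ is \emph{good} if $x_{t+1}\in\Xi$. A sequence $x$ is \emph{regular} if there is a good time among any $\lceil\log n\rceil$ consecutive ones.

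\begin{proposition}[Non-concentration]\label{nonconc}
Let $E\subseteq G$ be a Borel set and $V\ge1$. Let $\cA$ be the set of regular sequences $x$ such that $\rho_n\le r$, $L_n\ge\log V$ and $S_n\in E$. Then
$$\mu^{\otimes n}(\cA)\le e^{O(r)}\big(m(E)/V\big)^\theta.$$
\end{proposition}

The idea is to insert elements of $N$ at a bounded number of well chosen times. This moves $S_n$ by a polynomial map with a large Jacobian.

\begin{proof}
\emph{Step 1: insertions.} Let $\tau<n$, $I\subseteq\{0,\dots,\tau\}$ with $|I|\le k$, and $v\in N^I$. Define $\Theta_vx$ by replacing $x_{t+1}$ with $\kappa_t^{-1}v_t\kappa_t\,x_{t+1}$ for each $t\in I$, where $\kappa_t$ is computed from $x$. By induction on $j$,
$$S_j(\Theta_vx)=\Big(\prod_{t\in I,\,t<j}p_tv_tp_t^{-1}\Big)S_j(x),$$
the product being taken in increasing order. In particular the $\kappa_j$ are unchanged, and $\Theta_v\Theta_{v'}=\Theta_{vv'}$. We also get
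\begin{equation}\label{insert}
S_n(\Theta_vx)=p_\tau\,f_x(v)\,\kappa_\tau\,x_{\tau+1}\cdots x_n,\qquad f_x(v)=\prod_{t\in I}(p_\tau^{-1}p_t)\,v_t\,(p_\tau^{-1}p_t)^{-1}.
\end{equation}
The map $f_x$ depends only on $x_1,\dots,x_\tau$. It induces a polynomial map $\kn^I\to\kn$ of degree at most $s$, still denoted by $f_x$. By \eqref{insert}, the maps $f_{\Theta_{v'}x}$ and $v\mapsto f_x(vv')$ differ by a left and a right translation of $N$. Hence
\begin{equation}\label{stable}
\|f_{\Theta_{v'}x}^*\vol\|\ll\|f_x^*\vol\|\qquad\text{for }v'\in U^I.
\end{equation}

\emph{Step 2: choice of the times.} Let $x\in\cA$, let $t_0<\dots<t_w$ be its good times, and set $\tau=t_w$. As $x$ is regular and $n$ is large, we have $w\ge k$. Moreover, by \eqref{lip}, moving any time in $[0,n]$ to a nearest good time changes $\sigma_t$ by $O(r)$. Therefore
$$\cL_w(\sigma_{t_0},\dots,\sigma_{t_w})\ge L_n-O(r).$$
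Apply Lemma \ref{decomp} to $p_{t_0},\dots,p_{t_w}$. It yields $b$, $y$ and $(Q_j)$, and Lemma \ref{jac} gives $\|F_b^*\vol\|\ge e^{-O(r)}V$. By Lemma \ref{freeze}, a bound of the same form holds after freezing at $y$ all variables except those attached to a set $I$ of at most $k$ good times.

By the second part of Lemma \ref{decomp}, $f_x$ is obtained from this frozen map by a left translation in the target and the substitutions $v_j\mapsto Q_jv_j*y_j$. The inverse substitutions are polynomial, of bounded degree, with coefficients $e^{O(r)}$. So for some constant $C$,
\begin{equation}\label{big}
\|f_x^*\vol\|\ge e^{-Cr}V.
\end{equation}
There are $e^{O(r)}$ possible pairs $(I,\tau)$. It is thus enough to fix one, and to bound the measure of the set $\cA'$ of those $x\in\cA$ for which $\tau$ is the last good time, the times in $I$ are good, and \eqref{big} holds.

\emph{Step 3: averaging.} Let $\nu$ be the product measure on $G^n$ whose factor of index $t+1$ is $m$ for $t\in I\cup\{\tau\}$, and $\mu$ otherwise. Since $\varphi$ is bounded on $\Xi$, we have $\mu^{\otimes n}(\cA')\ll\nu(\cA')$. The map $\Theta_v$ preserves $\nu$, because it multiplies some of the Haar coordinates on the left by functions of the preceding coordinates. Hence, $dv$ being the normalized Haar measure on $U^I$,
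\begin{equation}\label{average}
\nu(\cA')=\int_{G^n}\int_{U^I}\mathbf 1_{\cA'}(\Theta_vx)\,dv\,d\nu(x).
\end{equation}
Suppose that $\Theta_vx\in\cA'$ for some $v\in U^I$. Then the Haar coordinates of $x$ lie in a fixed compact set $\Xi'$. The element $g=x_{\tau+2}\cdots x_n$ satisfies $|g|\le r$. Finally $\|f_x^*\vol\|\gg e^{-Cr}V$, by \eqref{stable}.

Fix all the coordinates other than $x_{\tau+1}$, subject to these conditions. Put $\Xi''=TK\Xi'$ and
$$\psi(u)=m\{z\in\Xi'':p_\tau uzg\in E\},\qquad u\in N.$$
This function is bounded by $m(\Xi'')$ and descends to $\kn=N/T$. By \eqref{insert}, the integral over $(v,x_{\tau+1})$ in \eqref{average} is at most $\int_{U^I}\psi(f_x(v))\,dv$.

For $z\in G$, the set $\{u\in N:u^{-1}z\in\Xi''\}$ lies in a translate of the compact set $N\cap\Xi''\Xi''^{-1}$. Fubini's theorem and the left invariance of $m$ then give
$$\int_N\psi(u)\,du\ll m(p_\tau^{-1}Eg^{-1})\le e^{O(r)}m(E),$$
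where we used that the modular function at $g^{\pm1}$ is $e^{O(r)}$. By Lemma \ref{spread},
$$\int_{U^I}\psi(f_x(v))\,dv\le e^{O(r)}\big(m(E)/V\big)^\theta.$$
The remaining coordinates range over a set of bounded measure, and the result follows.
\end{proof}

\subsection{The density formula}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\Xi$ with $\mu(\Xi)\ge1-e^{-q-2}$. The sequence $(X_1,\dots,X_n)$ is then regular outside an event of probability at most $n^{-q-1}$. For integers $r\ge\log n$ and $j\ge0$, let $\mathcal E_{r,j}$ be the event that it is regular and that
$$r-1<\rho_n\le r,\qquad j\le L_n<j+1.$$
Given $r$, this event is empty unless $j\ll nr$.

On $\mathcal E_{r,j}$, Proposition \ref{cover} confines $S_n$ to a fixed set of measure at most $e^{j+O(r)}$. Integrating $\varphi_n$ over the part of this set where $\varphi_n\le e^{-j-Ar}$, we get
$$\PP\big(\mathcal E_{r,j}\cap\{\cI_n\ge j+Ar\}\big)\le e^{O(r)-Ar}.$$
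On the other hand, the set $E=\{\varphi_n\ge e^{-j+Ar}\}$ has measure at most $e^{j-Ar}$. Proposition \ref{nonconc} with $V=e^j$ gives
$$\PP\big(\mathcal E_{r,j}\cap\{\cI_n\le j-Ar\}\big)\le e^{O(r)-\theta Ar}.$$
The implied constants do not depend on $A$. For $A$ large, the sum of these bounds over $j$ and $r\ge\log n$ is at most $n^{-q-1}$. This proves the first assertion, with $3A$ in place of $A$.

If $\mu$ has an exponential moment, Chernoff's bound shows that $\rho_n\ll_q\log n$ outside an event of probability $n^{-q}$. The second assertion follows from the Borel-Cantelli lemma.
\end{proof}

\subsection{Volume of balls}

\begin{proof}[Proof of Theorem \ref{balls}]
The number $\delta$ is finite, because $\log\|\Ad(p)^{\pm1}\|\ll|p|$.

Every point of $B(n)$ is a product of $n$ elements of $B(1)$. For such a sequence and $t\le t'$, we have $\sigma^J(p_t^{-1}p_{t'})\le\delta(t'-t)+O(1)$. So $L_n\le\delta n+O(1)$ by Lemma \ref{letters}. Proposition \ref{cover} with $r=\log n$ gives the upper bound.

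For the lower bound, choose $J$ with $\sup_p\sigma^J(p)/|p|=\delta$, and let $\beta(R)$ be the supremum of $\sigma^J$ on $B(R)$. Taking powers of elements of $P$ shows that $\liminf\beta(R)/R\ge\delta$. Now $\sigma(gg')=\sigma(g)+\sigma(\kappa(g)g')$. Together with \eqref{lip} and the fact that the metric is geodesic, this gives $\beta(R+R')\le\beta(R)+\beta(R')+O(1)$. By Fekete's lemma, $\beta(R)\ge\delta R-O(1)$. So there is $p\in P$ with $|p|\le R+O(1)$ and $\sigma^J(p)\ge\delta R-O(1)$.

Consider $f(y,y')=\Ad(p)^{-1}y*y'$. Up to sign, every minor of $\Ad(p)^{-1}$ on $\kn$ is a coefficient of $f^*\vol$, as one sees at the origin. The spectral radius of $\wedge^{|J|}\Ad(p)^{-1}$ is at least $e^{\sigma^J(p)}$, so $\|f^*\vol\|\gg e^{\delta R}$. Apply Lemma \ref{spread} to the indicator function of the image of the unit cube. It shows that $Y=(p^{-1}Up)U$ has measure $\gg e^{\delta R}$ in $N$. Since $N\cap B(2)$ is compact, $Y$ contains $\gg e^{\delta R}$ points at mutual distances greater than $2$. As $pY=UpU\subseteq B(R+O(1))$, the lower bound follows.
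\end{proof}

\section{Global limit theorems}\label{limit}

In this section $\mu$ has a finite second moment. By Theorem \ref{main}, it remains to understand $\rho_n$, the path $(\sigma_j)$, and the behavior of $\cL$ near a straight line.

\subsection{The projected walk}

\begin{lemma}\label{rho}
We have $\E\rho_n^2=o(n)$.
\end{lemma}

\begin{proof}
Let $Y_j=|X_j|\mathbf 1_{|X_j|>n^{1/4}}$, so that $\E Y_j\ll n^{-1/4}$. Replacing $1+|X_j|$ by $Y_j$ changes $\rho_n$ by $O(n^{1/4}\log n)$. The square of any sum of $\lceil\log n\rceil$ consecutive $Y_j$ is at most
$$\max_{j\le n}|X_j|^2+2\sum_{0<|i-j|\le\lceil\log n\rceil}Y_iY_j.$$
The first term has expectation $o(n)$, and the second $O(n^{1/2}\log n)$.
\end{proof}

When $G$ is solvable, the convergence of the projected walk is Donsker's theorem. In general we rely on the following result.

\begin{fact}[Benoist-Quint {\cite[Theorem 4.11(a)]{BQ}}]\label{BQ}
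Let $V_1,\dots,V_\ell$ be Euclidean spaces. Let $g_1,g_2,\dots$ be i.i.d.\ in $\prod_i\mathrm{GL}(V_i)$, with $\log\|g_1^{\pm1}\|$ square integrable. Assume that the semigroup generated by the support of their law acts strongly irreducibly on each $V_i$. Then there are $\lambda'\in\R^\ell$ and a centered Gaussian law on $\R^\ell$ toward which
$$n^{-1/2}\big((\log\|g_n\cdots g_1w_i\|)_{i\le\ell}-n\lambda'\big)$$
converges in law, uniformly in the unit vectors $w_i\in V_i$.
\end{fact}

\begin{proposition}\label{donsker}
There is $\lambda\in\ka$ such that $\big((\sigma_{\lfloor nt\rfloor}-nt\lambda)/\sqrt n\big)_{t\in[0,1]}$ converges in law to a centered Brownian motion $W$, whose covariance is non-degenerate on $\ka$. Moreover, $n^{-1/2}\max_{j\le n}\|\sigma_j-j\lambda\|$ is bounded in $L^{3/2}$.
\end{proposition}

\begin{proof}
\emph{Reduction to norms.} The space $\kn$ has a $P$-invariant flag with irreducible quotients of dimension $1$ or $2$. On each quotient the eigenvalues have a common modulus. So each $\sigma^i$ is a linear combination of morphisms $p\mapsto\log|\det\Ad(p)^{-1}|_{\mathfrak u}|$, where $\mathfrak u$ is a $P$-invariant subspace of $\kg$.

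Such a subspace defines an eigenvector of $P$ in $\wedge^{\dim\mathfrak u}\kg$. This eigenvector has a non-zero image $w$ in some irreducible subquotient $(V,\pi)$ of that $G$-module, and
$$\log\|\pi(g)^{-1}w\|=\log|\det\Ad(p(g))^{-1}|_{\mathfrak u}|+O(1).$$
A finite union of subspaces of $V$ that is invariant under the support of $\mu$ has a stabilizer of positive Haar measure. Since $G$ is connected, the union and each of its components are $G$-invariant. So Fact \ref{BQ} applies to finitely many such representations, with $g_j=(\pi(X_j)^{-1})_\pi$. Up to $O(1)$, the vector $\sigma_n$ is a linear image of the vector of logarithms of norms. Denote the latter by $n\lambda'+\Sigma_n$.

\emph{Convergence.} The Markov property and the uniformity in Fact \ref{BQ} give the convergence of the finite-dimensional distributions of $\Sigma_{\lfloor nt\rfloor}/\sqrt n$ to those of a Brownian motion. There is $C$ such that $\PP(\|\Sigma_j\|>C\sqrt j)\le1/2$ for all $j$ and all initial vectors. Stopping at the first exit from a ball, we get Ottaviani's inequality
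$$\PP\big(\max_{j\le n}\|\Sigma_j\|>R\big)\le2\,\PP\big(\|\Sigma_n\|>R-C\sqrt n\big).$$
Applied to blocks of length $\varepsilon n$, and combined with the Gaussian tails of the limit, it yields tightness.

It also yields $C'$ such that $\PP(\max_{j\le n}\|\Sigma_j\|>C'\sqrt n)\le1/2$ for all $n$ and all initial vectors. Consider the successive stopping times at which $\Sigma$ has moved by more than $C'\sqrt n$ since the previous one. Their number $\eta$ up to time $n$ satisfies $\PP(\eta\ge i)\le2^{-i}$, and
$$\max_{j\le n}\|\Sigma_j\|\ll(\eta+1)\big(\sqrt n+\max_{j\le n}|X_j|\big).$$
The bound in $L^{3/2}$ follows from H\"older's inequality.

\emph{Non-degeneracy.} Let $\chi\ne0$ be a linear form on $\ka$, and choose $Y\in\kp$ with $\chi(\sigma(\exp Y))=1$. Since $\mu$ is absolutely continuous, $\mu^{*2}$ dominates a multiple of $m$ on some open set. Let $z$ be uniform in a smaller open set, and let $\xi$ be independent and uniform in a small interval $[-\varepsilon,\varepsilon]$. There is $c\in(0,1)$ such that, for all $\kappa\in K$, the measure $\mu^{*2}$ dominates $c$ times the law of $\kappa^{-1}\exp(\xi Y)\kappa z$.

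We can therefore generate $(S_{2j})$ as follows. At each step, toss a coin that shows heads with probability $c$. On heads, use an increment of the above form with $\kappa=\kappa(S_{2j})$. On tails, use the residual law, which depends only on $\kappa(S_{2j})$. The variables $\xi$ do not affect the cosets $PS_{2j}$. By \eqref{lip}, $\chi(\sigma_{2n})$ is thus the sum of the $\xi$'s attached to heads and of a term that does not depend on any $\xi$. The modulus of its characteristic function at $n^{-1/2}$ is at most
$$\big(1-c+c\,|\E\cos(\xi/\sqrt n)|\big)^n,$$
whose limit is less than $1$. Hence $\chi(W(1))$ is not constant.
\end{proof}

\subsection{Central limit theorem and convergence rate}

\begin{lemma}\label{line}
There is $\varepsilon>0$ such that for every continuous path $\gamma$ in $\ka$ and every $t\geq0$, setting $\gamma_\lambda(t)=t\lambda+\gamma(t)$,
$$0\le\cL_t(\gamma_\lambda)-th-\cL_t^\lambda(\gamma)\ll\sup_{0\le t'\le t''\le t}\big(\|\gamma(t'')-\gamma(t')\|-\varepsilon(t''-t')\big).$$
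\end{lemma}

\begin{proof}
For the first inequality, give length zero in \eqref{defL} to the intervals carrying a non-dominant letter.

For the second, take an optimal word and optimal times. Replace each non-dominant letter $\chi$ by the last dominant letter $\chi'$ preceding it, or by the first dominant letter of the word if none precedes it. If the word has no dominant letter, use one fixed dominant letter throughout; it occurs in some word by Lemma \ref{letters}. The new sum is at most $th+\cL_t^\lambda(\gamma)$. On an interval $[t',t'']$, the replacement costs
$$(\chi-\chi')\big(\gamma(t'')-\gamma(t')\big)-\big(h-\chi(\lambda)\big)(t''-t').$$
There are finitely many letters, and $h-\chi(\lambda)>0$ for the non-dominant ones. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
Theorem \ref{main} with $q=2$ shows that almost surely $|\cI_j-L_j|\le A\rho_j$ for all large $j$. Since $\rho_j$ is non-decreasing, Lemma \ref{rho} gives $\max_{j\le n}|\cI_j-L_j|=o(\sqrt n)$ in probability.

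Let $\gamma$ be the linear interpolation of $(\sigma_j-j\lambda)_j$. Then $L_{\lfloor t\rfloor}=\cL_t(\gamma_\lambda)+O(\rho_n)$ for $t\le n$. By Proposition \ref{donsker}, the supremum in Lemma \ref{line} at $t=n$ is $o(\sqrt n)$ in probability. Indeed, fix $\eta>0$. With probability tending to one, intervals longer than $\eta n$ contribute negatively. Shorter intervals are controlled by the modulus of continuity of the rescaled path, and we then let $\eta\to0$.

Hence, uniformly in $t\in[0,1]$ and in probability,
$$\frac{\cI_{\lfloor nt\rfloor}-nth}{\sqrt n}=\cL_t^\lambda\big(n^{-1/2}\gamma(n\,\cdot)\big)+o(1).$$
As $\cL^\lambda$ is Lipschitz for the uniform norm, Proposition \ref{donsker} concludes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
We have $\varphi_n\le\|\varphi\|_\infty$, so $\cI_n$ is bounded below. For $C$ large, $e^{-C|g|}$ is integrable on $G$, whence $\PP(\cI_n>C|S_n|+R)\ll e^{-R}$. Thus $\cI_n$ is $O(n)$ in $L^2$, and so is $L_n$. Theorem \ref{main} with $q=4$ and the Cauchy-Schwarz inequality give
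\begin{equation}\label{L1}
\E|\cI_n-L_n|\ll\E\rho_n=o(\sqrt n).
\end{equation}
By Lemma \ref{letters}, the value of $\cL_n$ on the straight path $t\mapsto t\lambda$ is $nh$. So $|L_n-nh|\ll\max_{j\le n}\|\sigma_j-j\lambda\|$. By Proposition \ref{donsker}, the variables $(L_n-nh)/\sqrt n$ are uniformly integrable. They converge in law to $Z$, so their expectations converge to $\E Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BE}]
Here $P=G$, so $(\sigma_j)$ is a random walk on $\ka$ with an exponential moment. Zaitsev's multidimensional version of the Koml\'os-Major-Tusn\'ady theorem \cite{Za} provides a coupling for which $\max_{j\le n}\|\sigma_j-j\lambda-W(j)\|\ll_q\log n$ outside an event of probability $n^{-q-1}$.

Gaussian tail bounds, summed over pairs of integer times, control two more quantities outside an event of the same probability. The oscillation of $W$ on each unit subinterval of $[0,n]$ is $O_q(\log n)$, and so is the supremum in Lemma \ref{line} for $\gamma=W$ and $t=n$. Therefore
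$$L_n=nh+\cL_n^\lambda(W)+O_q(\log n).$$
By Brownian scaling, $\cL_n^\lambda(W)$ has the law of $\sqrt n\,Z$. Theorem \ref{main}, together with the Chernoff bound on $\rho_n$, gives the first assertion. For the second, take $q=4$ and bound the contribution of the exceptional event as in \eqref{L1}.
\end{proof}

\subsection{The Gaussian case}

\begin{proof}[Proof of Theorem \ref{gauss}]
By Lemma \ref{letters}, the dominant letters are the forms $a^J$ with
$$\{i:\lambda^i>0\}\subseteq J\subseteq\{i:\lambda^i\ge0\}.$$
Condition i) says exactly that they all coincide on $\ka$.

If i) holds, call $\chi$ the unique dominant letter. Then $Z=\chi(W(1))$ is a centered Gaussian variable. If $h>0$, then $\chi\neq0$, so $Z$ is non-constant by Proposition \ref{donsker}. If $h=0$, we may take $J=\emptyset$, and $Z=0$.

If i) fails, let $\chi\ne\chi'$ be dominant letters. Giving the whole time interval to one of them, we see that
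$$Z\ge\max(\xi,\xi'),\qquad\text{where }\xi=\chi(W(1)),\quad\xi'=\chi'(W(1)).$$
Since $W$ is non-degenerate, $\xi-\xi'$ has positive variance. So $\E Z\ge\frac12\E|\xi-\xi'|>0$.

Suppose that $Z$ is Gaussian. Comparing upper tails, its variance is at least the larger of the variances of $\xi$ and $\xi'$. Comparing lower tails, it is at most the variance of $(\xi+\xi')/2$. The latter is strictly smaller, by the parallelogram identity. This contradiction shows that ii) fails.
\end{proof}

\end{document}
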